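\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ud}{\mathrm d}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\sA}{\mathcal A}
\newcommand{\sD}{\mathcal D}
\newcommand{\sK}{\mathcal K}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Chaos for the Navier--Stokes equations with L\'evy noise]{A positive Lyapunov exponent for the Navier--Stokes equations driven by a L\'evy noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the two-dimensional Navier--Stokes equations with an additive, time-homogeneous L\'evy noise can be chaotic. On every non-square rectangular torus we construct such a noise for which the top Lyapunov exponent of the full equations, without Galerkin truncation, is strictly positive. The proof rests on a strongly sheared Hopf bifurcation near a Kolmogorov flow, on a large jump that controls the global dynamics, and on moment estimates that keep the linearized solution away from high frequencies.
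\end{abstract}
\tableofcontents

\section{Introduction}
In this article we ask whether a viscous fluid driven by a L\'evy noise is chaotic, in the sense that infinitesimal perturbations of the velocity grow exponentially in time. Nguyen, Tawri and Temam \cite{NTT} constructed global martingale and pathwise solutions for a class of L\'evy-driven equations that includes the Ladyzenskaya--Smagorinsky model of turbulence. Once the random dynamics exists, sensitivity to the initial state is the first property that one expects of such a model. We prove this property for the two-dimensional Navier--Stokes equations, that is, for the equation of \cite{NTT} without the monotone operator. In abstract form our equation reads
\begin{equation}\label{spde}
\ud u+[Au+B(u,u)]\,\ud t=f\,\ud t+\sigma\,\ud W+\int_{E_0}k_\vartheta\,\ud\hat\pi(t,\vartheta)+\int_{E\setminus E_0}Mb\,\ud\pi(t,\vartheta).
\end{equation}
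The right-hand side is the differential of a L\'evy process. It consists of a constant drift, a Wiener part, small jumps and large jumps, none of which depends on $u$.

Positive Lyapunov exponents are known for finite-dimensional fluid models. Bedrossian, Blumenthal and Punshon-Smith \cite{BBP1} developed a method for weakly damped stochastic differential equations, and \cite{BP} applies it to Galerkin truncations of the Navier--Stokes equations. For the equations themselves, the exponent is negative at large viscosity \cite{Ma}. Lower bounds which allow it to be negative are proved in \cite{HPRY}, and the associated projective process is studied in \cite{PR}. The positive exponent of \cite{BBP2} concerns particle trajectories rather than the velocity field. To our knowledge, no additive white-in-time forcing was known for which the stationary Navier--Stokes dynamics has a positive exponent.

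Our main result, Theorem \ref{main}, provides such a forcing. The expansion comes from the shear-induced chaos of Wang and Young \cite{WY}; see also \cite{LY,CE}. Lu, Wang and Young \cite{LWY} extended this mechanism to periodically kicked parabolic equations, locally and assuming a strongly sheared Hopf bifurcation. To use it for \eqref{spde} we must overcome three difficulties.

First, the bifurcation has to be found in the Navier--Stokes equations. We obtain it by adding two Fourier modes to a critical Kolmogorov flow. Second, a L\'evy noise eventually drives the solution out of every neighborhood, into regions where nothing is known about the dynamics. We construct a single large jump which brings back all the states of an absorbing ball. Third, during an excursion the perturbation may move to high frequencies, where it could lose more than it ever gained. We show that the Wiener part limits this loss, at a cost which is only logarithmic in $\sigma$. The idea that noise prevents this escape is due to Hairer and Rosati \cite{HR}. Our proof uses the Cameron--Martin theorem and logarithmic convexity.

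The noise is designed for our purpose. We do not treat a purely Gaussian forcing at large Reynolds number, nor the Ladyzenskaya--Smagorinsky operator.

The paper is organized as follows. Section \ref{frame} fixes the framework and Section \ref{results} states the theorem. We construct the force in Section \ref{force} and the jumps in Section \ref{jumps}. Section \ref{linear} contains the estimates for the linearized equation. In Section \ref{limit} we let the noise parameter tend to zero and conclude. The appendix contains a stability computation for the Kolmogorov flow.

\section{Mathematical framework}\label{frame}
Fix $\alpha>1$ and let $\mathcal O=(\R/2\pi\alpha^{-1}\Z)\times(\R/2\pi\Z)$, with coordinates $(x,y)$. Let $H$ be the space of square-integrable, divergence-free vector fields of zero mean, with inner product $(\cdot,\cdot)$ and norm $|\cdot|$. Let $P$ be the projector onto $H$. We set $A=-\Delta$, $\|u\|_r=|A^{r/2}u|$, $\|u\|=\|u\|_1$, and
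\[
V=D(A^{1/2}),\qquad X=D(A^{3/2}).
\]
Distances between velocity fields are taken in $X$. The least eigenvalue of $A$ is $1$. Since $\alpha>1$, its eigenspace is spanned by $b=\sin y\,e_1$ and $\cos y\,e_1$.

The bilinear term $B(u,v)=P(u\cdot\nabla v)$ satisfies
\begin{equation}\label{cancel}
(B(u,u),u)=(B(u,u),Au)=0.
\end{equation}
We write $B_aw=B(a,w)+B(w,a)$, and $\mathsf D\psi$ for the symmetric gradient of $\psi$. An integration by parts gives
\begin{equation}\label{tri}
(B_aw,\psi)=-2\int_{\mathcal O}a\cdot(\mathsf D\psi)w,\qquad B_a^*\psi=-2P\big((\mathsf D\psi)a\big).
\end{equation}
We extend the last expression bilinearly to complex fields. For the modes $\mathbf e_j=\nabla^\perp e^{ij\cdot(x,y)}$, with $j\in(\alpha\Z\times\Z)\setminus\{0\}$, it becomes
\begin{equation}\label{fourier}
B^*_{\mathbf e_k}\mathbf e_j=\frac{(k\times j)(2k\cdot j+|j|^2)}{|j+k|^2}\,\mathbf e_{j+k},
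\end{equation}
which is read as zero if $j+k=0$.

We now describe the noise, which depends on a small parameter $\ep$. The Wiener process $W$ has covariance $A^{-5}$, and $\sigma=\ep^4$. The Poisson random measure $\pi$ is independent of $W$. Its mark space is $E=E_0\cup\{*\}$, with $E_0=\R/2\pi\Z$, and its intensity is
\[
\ud t\otimes\Big(\ep\,\frac{\ud\vartheta}{2\pi}+\ep^3\delta_*\Big).
\]
We take $k_\vartheta=k_1\cos\vartheta+k_2\sin\vartheta$, with $k_1,k_2\in H$ smooth. Since $k_\vartheta$ has mean zero, compensating $\pi$ on $E_0$ has no effect. We call the jumps $k_\vartheta$ \emph{kicks} and the jumps $Mb$ \emph{resets}. The solution operator of $u'+Au+B(u,u)=f$ is denoted by $S_t$.

For an integer $n$, let $z_n(t)=\sigma\int_n^te^{-(t-s)A}\ud W(s)$. A time interval is \emph{quiet} if $\sup_{[n,n+1]}\|z_n\|_3\le\sigma^{1/2}$ for each unit interval $[n,n+1]$ that it meets. For a given $n$ this bound fails with probability at most $Ce^{-c/\sigma}$. On bounded quiet intervals, and for bounded data, the Wiener term changes the solution by $O(\sigma^{1/2})$.

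If a deterministic force $h$ has norm at most $\sigma$ in $L^2(0,\infty;D(A^{5/2}))$, then the Cameron--Martin formula gives, for every measurable set of paths $\mathcal S$,
\begin{equation}\label{CM}
\bP\Big(\sigma W+\int_0^\cdot h\,\ud s\in\mathcal S\Big)\le2\,\bP(\sigma W\in\mathcal S)^{1/2}.
\end{equation}

Equation \eqref{spde} is solved between the jumps as in the Gaussian case \cite{KS}. Put $\rho(t)=1+\|u(t)\|_3$. If $u(0)$ has finite moments of all orders in $X$, then so has $\sup_{[n,n+1]}\rho$, and
\begin{equation}\label{mom}
\limsup_{n\to\infty}\bE\sup_{[n,n+1]}\rho^r\le C_r\qquad(r\ge1),
\end{equation}
with $C_r$ independent of $u(0)$ and of $\ep\le1$. This is the usual estimate of \cite[Chapter 2]{KS}. One applies the It\^o formula to powers of $\|u\|$, using \eqref{cancel}, and then to powers of $\|u\|_3$, using $|(B(u,u),A^3u)|\le\frac14\|u\|_4^2+C(1+\|u\|)^{C}$. The jumps are smooth and bounded, so they contribute terms of lower order. The same estimate shows that stationary measures exist and have all their moments in $X$.

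\section{The main result}\label{results}
Since the noise is additive, the linearization of \eqref{spde} along a solution $u$ is
\begin{equation}\label{lin}
w'+Aw+B_uw=0,\qquad w(0)=w_0.
\end{equation}

\begin{defn}
Let $u(0)$ be distributed according to an ergodic stationary measure of \eqref{spde}, and let $J_t\in\mathcal L(H)$ be the solution operator of \eqref{lin}. The \emph{top Lyapunov exponent} of this measure is
\[
\Lambda=\lim_{n\to\infty}\frac1n\log\|J_n\|=\lim_{n\to\infty}\frac1n\bE\log\|J_n\|\qquad\text{a.s.}
\]
The limits exist and agree by Kingman's theorem and \eqref{mom}.
\end{defn}

\begin{thm}\label{main}
Let $\alpha>1$. There exist a trigonometric polynomial $f\in H$, smooth fields $k_1,k_2\in H$, and numbers $M,\ep_0>0$ with the following property. Let $0<\ep\le\ep_0$. For every initial datum with finite moments of all orders in $X$, and every $w_0\in V\setminus\{0\}$,
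\begin{equation}\label{growth}
\liminf_{n\to\infty}\frac1n\,\bE\log|w(n)|\ge\ep .
\end{equation}
In particular, every ergodic stationary measure of \eqref{spde} has top Lyapunov exponent $\Lambda\ge\ep>0$.
\end{thm}

\begin{rem}
The stationary measure is in fact unique, although we do not use this. The transition probabilities of \eqref{spde} dominate a multiple of those of the equation without jumps, and the latter are mutually equivalent \cite{FM,Fe}. Hence two ergodic measures cannot be singular.
\end{rem}

\section{Construction of the force}\label{force}
For a large integer $N$ and real parameters $R,m,\delta$, let
\[
U_{R,m}=N(R\sin Ny+m\cos2Ny)\,e_1,\qquad f_{R,m,\delta}=AU_{R,m}+\delta\cos(3\alpha x)\,e_2 .
\]
When $\delta=0$, $U_{R,m}$ is a steady state. Let $\tau_h$ denote the translation by $h$ in $x$. We call a field \emph{symmetric} if it is invariant under $\tau_{2\pi/3\alpha}$. All the forces above are symmetric.

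In the proofs of this section we use the Navier--Stokes scaling to replace $N$ by $1$ and $\alpha$ by the small number $\kappa=\alpha/N$. We write $\langle\cdot\rangle$ for the average in $y$. The long-wave instability behind the computations is classical \cite{MS,Si}.

\begin{lem}\label{spec}
For $N$ large there is $R_c$ such that $-A-B_{U_c}$, with $U_c=U_{R_c,0}$, has a double eigenvalue $0$, with eigenvectors proportional to $e^{\pm i\alpha x}$. The rest of its spectrum lies in $\{\Re\lambda<0\}$. If $\lambda(R,m)$ is the continuation of the eigenvalue associated with $e^{i\alpha x}$, then $(R,m)\mapsto\lambda$ is a local diffeomorphism at $(R_c,0)$.
\end{lem}

\begin{proof}
Consider first the perturbations $ve^{i\kappa x}e_2+\nabla^\perp(e^{i\kappa x}\tilde\psi(y))$, where $v\in\mathbb C$ and $\tilde\psi$ is $2\pi$-periodic with zero average. In the variables $(v,\tilde\psi)$ the operator is analytic in $\kappa$. At $\kappa=0$ it is triangular, with diagonal entries $0$ and $\partial_y^2$. So for small $\kappa$ it has exactly one eigenvalue $\lambda$ with $\Re\lambda>-\frac12$, which is simple and analytic in $(\kappa,R,m)$.

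With $U=R\sin y+m\cos 2y$, the stream function of the eigenvector solves
\[
(\lambda+i\kappa U)(\psi''-\kappa^2\psi)-i\kappa U''\psi=(\partial_y^2-\kappa^2)^2\psi,\qquad\langle\psi\rangle=1 .
\]
Averaging gives $\lambda=-\kappa^2-i\kappa\langle U\psi\rangle$. Expanding $\psi=1+i\kappa\psi_1+(i\kappa)^2\psi_2+\dots$, we find $\psi_1''=-U$ and $\psi_2''=\psi_1\psi_1''-\psi_1'^2+\text{const}$. Therefore
\[
\lambda=\kappa^2(\langle\psi_1'^2\rangle-1)+3i\kappa^3\langle\psi_1\psi_1'^2\rangle+O(\kappa^4).
\]
Here $\psi_1=R\sin y+\frac m4\cos2y$. At $m=0$ the eigenvalue is real, by \eqref{rec} below, and
\[
\lambda=\kappa^2\big(\tfrac12R^2-1\big)+O(\kappa^4),\qquad\partial_m\operatorname{Im}\lambda=-\tfrac9{16}R^2\kappa^3+O(\kappa^4).
\]
This gives $R_c=\sqrt2+O(\kappa^2)$ and the last assertion. All the other perturbations are stable by Lemma \ref{bloch}.
\end{proof}

\begin{prop}\label{hopf}
Fix $N$ large and set $f_c=AU_c$. For every $\beta_0$, and arbitrarily close to $f_c$, there is a smooth curve of forces $f_\mu$ of the form $f_{R,m,\delta}$, with symmetric steady states $u_\mu$ near $U_c$, such that the following holds.

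The linearization at $u_\mu$ has simple eigenvalues $\mu\pm i\omega$, with $\omega>0$, and the rest of its spectrum lies in $\{\Re\lambda<0\}$. The equation on the center manifold has the normal form
\begin{equation}\label{nf}
\dot z=(\mu+i\omega)z-a_*(1+i\beta)|z|^2z+O(|z|^4+|\mu||z|^3),\qquad a_*>0,\quad|\beta|\ge\beta_0 .
\end{equation}
\end{prop}

\begin{proof}
Consider the two-dimensional center manifold at $U_c$, with parameters $(R,m,\delta)$. The translation $\tau_{2\pi/3\alpha}$ acts on its complex coordinate as a rotation of order three. Hence the reduced equation is
\begin{equation}\label{Z3}
\dot z=\lambda z+Q\bar z^2+C|z|^2z+O(|z|^4),
\end{equation}
with coefficients depending smoothly on the parameters. When $\delta=0$ all translations are symmetries, so $Q=0$.

\noindent\underline{Step 1}: We show that $\Re C<0$ and $\partial_\delta Q\ne0$ at $(R_c,0,0)$.

Write $u=v(x)e_2+(\psi_y,-\psi_x)$, with $\langle\psi\rangle=0$. We solve the fluctuating part of the steady equations for $\psi$, as a formal power series in $v$. Each coefficient is analytic in $\kappa$, because the operator to be inverted is $\partial_y^2+O(\kappa)$ on functions of zero average. The averaged equation then reads $\mathcal R(v)+\delta\cos3\kappa x=0$, after rescaling $\delta$, where
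\[
\mathcal R(v)=v_{xx}+\partial_x\langle\psi_x\psi_y\rangle .
\]
The reflection $y\mapsto\pi-y$ shows that $\mathcal R$ is odd.

At order zero in $\kappa$ the equation for $\psi$ is $v\psi_{yy}=\psi_{yyy}+R\sin y$. Its solution is $\psi=-R(1+v^2)^{-1/2}\cos(y-\arctan v)$. Thus, coefficient by coefficient,
\[
\mathcal R(v)=\partial_x\Big[\Big(1-\frac{R^2}{2(1+v^2)^2}\Big)v_x\Big]+O(\kappa^3).
\]
The cubic part of the leading term is $\frac13R^2\partial_x^2(v^3)$.

By Lemma \ref{spec}, the linear part of $\mathcal R$ vanishes on $e^{\pm i\kappa x}$ but not on $e^{\pm2i\kappa x}$ or $e^{\pm3i\kappa x}$. Since $\mathcal R$ is odd, up to terms of order three in $(z,\delta)$ we have
\[
v=ze^{i\kappa x}+\delta'e^{3i\kappa x}+\text{c.c.},
\]
where $\delta'$ is a nonzero multiple of $\delta$. At order three, the component of $\mathcal R(v)$ along $e^{i\kappa x}$ is therefore
\[
-R^2\kappa^2\big[(1+O(\kappa))|z|^2z+(1+O(\kappa))\delta'\bar z^2+O(\delta'^2z)\big].
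\]

At $(R,m)=(R_c,0)$ the field \eqref{Z3} has no term of order less than three in $(z,\delta)$. So at order three it equals this Lyapunov--Schmidt expression, divided by the pairing of the kernel and cokernel vectors, both normalized by their $y$-averages. The triangular structure at $\kappa=0$ shows that this pairing is $1+O(\kappa)$. Step 1 follows for $N$ large.

\noindent\underline{Step 2}: Fix a small $\delta\ne0$. By Lemma \ref{spec} we can choose $(R,m)$ so that $\lambda=\mu+i\omega$, for any small $\mu$ and $\omega>0$. Then $|Q|\ge c|\delta|$, while $C$ stays close to its critical value.

At $\mu=0$, the substitution $z\mapsto z+\frac{iQ}{3\omega}\bar z^2$ removes the quadratic term of \eqref{Z3} and replaces $C$ by
\[
C-\frac{2i|Q|^2}{3\omega}.
\]
The real part is unchanged, and the imaginary part is unbounded as $\omega\to0$. It remains to take $\omega$ small.
\end{proof}

\section{Construction of the jumps}\label{jumps}
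Suppose that $|f|\le|f_c|+1$ and $\|k_\vartheta\|\le1$. Consider a quiet interval $[t_0,t]$ with no reset and at most five kicks per unit time. For small $\ep$, the enstrophy inequality gives
\begin{equation}\label{absorb}
\|u(t)\|\le\tfrac12R_0+Ce^{-(t-t_0)/4}\|u(t_0)\|,
\end{equation}
where $R_0$ depends only on $f_c$. We fix this $R_0$.

\subsection{The large jump}
The next proposition relies on enhanced dissipation, in the manner of \cite{CKRZ,LX}.

\begin{prop}\label{reset}
Let $f$ be a force $f_{R,m,\delta}$ sufficiently close to $f_c$, and let $u_*$ be its symmetric steady state near $U_c$. For every $r>0$ there are $M$ and $T_*$ such that
\[
\|u_0-Mb\|\le R_0\quad\Longrightarrow\quad\|S_{T_*}u_0-u_*\|_3\le r .
\]
\end{prop}

\begin{proof}
Write $S_tu_0=Me^{-t}b+v$, so that
\[
v'+Av+Me^{-t}B_bv+B(v,v)=f .
\]

\noindent\underline{Step 1}: Bounds independent of $M$.

Let $G(v)=\|v\|^2-|v|^2$. Since $(A-1)b=0$, \eqref{cancel} gives $(B_bv,(A-1)v)=0$. Hence $G(v)$ satisfies an energy inequality in which $M$ does not appear. It bounds in $V$ the part of $v$ orthogonal to the first eigenspace.

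The term $B_bv$ has zero average in $x$, and the $x$-average of $B(v,v)$ is quadratic in the $x$-dependent part of $v$. So the component in the first eigenspace is bounded too. Thus $\|v(t)\|\le C$, uniformly in $t$, $M$ and $f$.

The difference $d=v-\tau_hv$ has zero average in $x$, so $G(d)$ is comparable to $\|d\|^2$. With $g=f-\tau_hf$ it solves
\[
d'+Me^{-t}B_bd=-Ad-B(v,d)-B(d,\tau_hv)+g .
\]
Since $|B(v,d)+B(d,\tau_hv)|\le C\|d\|^{1/2}\|d\|_2^{1/2}$, we obtain
\begin{equation}\label{Gd}
\frac{\ud}{\ud t}G(d)+c\|d\|_2^2\le C\big(G(d)+|g|^2\big).
\end{equation}

\noindent\underline{Step 2}: The operator $B_b$ has no eigenvector.

On the fields in $V$ with zero $x$-average, $B_b$ is skew-adjoint for the inner product $G$. An eigenvector would give $k\in\alpha\Z\setminus\{0\}$, $c\in\R$ and a nonzero $\psi\in H^2$ with
\[
(\sin y-c)(\psi''-k^2\psi)+\psi\sin y=0 .
\]
If $c=0$, then $\psi=0$ because $k^2>1$.

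If $c\ne0$, the condition $\psi''\in L^2$ forces $\psi$ to vanish at the zeros of $F=\sin y-c$, together with $\psi'$ at a double zero. The function $\chi=\psi/F$ solves $(F^2\chi')'=k^2F^2\chi$. We multiply by $\bar\chi$ and integrate between consecutive zeros of $F$, or over the circle if there are none. The boundary terms vanish, and again $\psi=0$.

The embedding $V\subset H$ is compact, so the RAGE theorem for operators without point spectrum (see \cite{CKRZ}) gives
\begin{equation}\label{rage}
\sup_{G(d)\le1}\frac1S\int_0^S|e^{-sB_b}d|^2\,\ud s\longrightarrow0\qquad(S\to\infty).
\end{equation}

\noindent\underline{Step 3}: There is $M_0$ such that, if $Me^{-t}\ge M_0$ on $[t_0,t_0+1]$, then
\begin{equation}\label{half}
G(d(t_0+1))\le\tfrac12\big(G(d(t_0))+|g|^2\big).
\end{equation}
Normalize the bracket to be $1$. By \eqref{Gd}, the right-hand side of the equation for $d$ is bounded in $L^2(t_0,t_0+1;H)$.

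Divide $[t_0,t_0+1]$ into intervals of length $S$ in the fast time $s=\int Me^{-t}\ud t$. On each of them, $d$ differs in $H$ from an orbit of $e^{-sB_b}$ by at most $Ce^{CS}(S/M_0)^{1/2}$. By \eqref{rage}, taking first $S$ and then $M_0$ large makes $\int|d|^2\ud t$ as small as we wish. Interpolation with \eqref{Gd} does the same for $\int G(d)\,\ud t$.

For any $\ell\in(0,1)$, \eqref{Gd} also gives $G(d(t_0+1))\le C(\ell^{-1}\int G(d)\,\ud t+\ell)$. This proves \eqref{half}.

\noindent\underline{Step 4}: Take $M=M_0e^n$. Iterating \eqref{half} gives $G(d(n))\le C2^{-n}+|f-\tau_hf|^2$. Thus $S_nu_0$ is bounded in $V$ independently of $n$ and $f$. It lies within $C(2^{-n/2}+|f-f_c|)$ of the $x$-independent fields, and within $C2^{-n/2}$ of the symmetric fields.

For the force $f_c$, the $x$-independent solutions obey the heat equation and converge to $U_c$. By Lemma \ref{spec}, $U_c$ is linearly stable among symmetric fields. So for $f$ close to $f_c$, the state $u_*$ attracts uniformly the symmetric fields in a fixed neighborhood of $U_c$.

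By continuity, if $f$ is close to $f_c$ and $n$ is large, the symmetric part of $S_nu_0$ enters this neighborhood after a fixed time. It then comes within $r/2$ of $u_*$ after a further time independent of $n$. Increasing $n$ makes the effect of the non-symmetric part smaller than $r/2$.
\end{proof}

\subsection{The small jumps}
Let $\Gamma=\{\gamma(\theta):\theta\in\R/2\pi\Z\}$ be a hyperbolic attracting periodic orbit of $S_t$, with $\theta$ proportional to time. Its \emph{asymptotic phase} $\Theta$ is the smooth function on the basin of $\Gamma$ such that $S_tu-S_t\gamma(\Theta(u))\to0$; see \cite{He}. We have $D\Theta(u)=D\Theta(S_tu)DS_t(u)$. By parabolic smoothing, $D\Theta(u)$ is therefore a functional on $H$, and it depends smoothly on $u\in X$.

\begin{prop}\label{skeleton}
There exist $f,k_1,k_2,M$, numbers $T_*,r_0>0$, a hyperbolic attracting periodic orbit $\Gamma$, a compact set $\sK$ and bounded sets $\sA,\sD\subset X$ with the following properties. In (ii) and (iii), the solution is driven only by $f$ and by at most five kicks at arbitrary times.
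\begin{enumerate}
\item[(i)] $S_tu$ converges to $\Gamma$ uniformly on the $r_0$-neighborhood $\sA'$ of $\sA$, and to $\sK$ uniformly on $\sD$.
\item[(ii)] A solution starting within $r_0$ of $\Gamma$ stays in $\sA$. A solution starting within $r_0$ of $\sK$ stays in $\sD$.
\item[(iii)] If $\|u(0)-Mb\|\le R_0$, then $u(t)\in\sD$ for all $t\ge T_*$.
\item[(iv)] If $\dist(u,\sK)\le r_0$, then $u+k_\vartheta\in\sA$ for at least half of the values of $\vartheta$.
\item[(v)] For every $\theta$, the function $\chi_\theta(\vartheta)=D\Theta(\gamma(\theta)+k_\vartheta)\gamma'(\theta)$ has only simple zeros, and $\frac1{2\pi}\int\log|\chi_\theta|\,\ud\vartheta\ge3$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\xi=1/10$ and $\beta_0=20e^4$. Take the curve $f_\mu$ of Proposition \ref{hopf} so close to $f_c$ that Proposition \ref{reset} applies.

We use the center manifold theorem together with the smoothness of the strong stable foliation \cite{He,CLL}. These give coordinates $(z,Y)$ near $u_\mu$, of any finite smoothness in $(u,\mu)$, in which $z$ obeys the closed equation \eqref{nf} and a suitable norm of $Y$ decreases exponentially. Let $\sD=\{|z|\le r_1,\ \|Y\|\le r_1\}$, with $r_1$ small and independent of $\mu$. Choose $M$ and $T_*$ by Proposition \ref{reset}, applied at $\mu=0$, so that the image lies in $\{|z|,\|Y\|\le r_1/4\}$.

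Now let $\mu>0$ be small, and put $Z=z\sqrt{a_*/\mu}$. On bounded sets and in $C^4$,
\begin{equation}\label{SL}
\dot Z=i\omega Z+\mu\big[Z-(1+i\beta)|Z|^2Z\big]+O(\mu^{3/2}).
\end{equation}
This yields a hyperbolic attracting orbit $\Gamma$ close to $\{|Z|=1,\ Y=0\}$. It attracts all the points of $\sD$ with $z\ne0$. Let $\sK$ be the closed disc that it bounds in the center manifold.

Choose $k_1,k_2$ in the center eigenspace so that $DZ(u_\mu)k_\vartheta=\xi e^{i\vartheta}$. Then $\|k_\vartheta\|_3=O(\sqrt\mu)$. Within distance $O(\sqrt\mu)$ of $u_\mu$, a kick changes $Z$ by $\xi e^{i\vartheta}+O(\sqrt\mu)$. Let
\[
\sA=\{1/30\le|Z|\le3,\ \|Y\|\le C\sqrt\mu\},
\]
with $C$ large.

Between kicks, $|Z|$ moves towards $1+o(1)$. Five kicks change it by at most $\frac12+o(1)$. This gives (i) and (ii), for $r_0$ small depending on $\mu$. Property (iii) follows by continuity in $\mu$ and in the kicks on $[0,T_*]$. Property (iv) holds because $|Z+\xi e^{i\vartheta}|\ge\xi$ for at least half of the values of $\vartheta$.

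For (v), note that $\Theta$ is a function of $Z$. As $\mu\to0$, the time-$1/\mu$ map of \eqref{SL}, followed by a rotation, converges in $C^3$ to the time-one map of $\dot Z=Z-(1+i\beta)|Z|^2Z$. For this map the unit circle is normally hyperbolic and consists of orbits that rotate rigidly. Its strong stable leaves are the level sets of
\[
\Theta_0=\arg Z-\beta\log|Z| .
\]
The strong stable foliation depends continuously on the map \cite{HPS}. Moreover $\Theta$ increases at a constant rate along \eqref{SL}. Hence $\Theta\to\Theta_0$ in $C^2$ on compact annuli, after fixing the origin of the phase; compare \cite{WY,LWY}.

It follows that $\chi_\theta$ converges in $C^1$, uniformly in $\theta$, to
\[
\frac{1+\xi\cos\varphi-\beta\xi\sin\varphi}{|1+\xi e^{i\varphi}|^2},\qquad\varphi=\vartheta-\theta .
\]
This function has two simple zeros. By Jensen's formula, the mean of the logarithm of its modulus is $\log\big(\frac12\xi\sqrt{1+\beta^2}\big)\ge4$. We fix $\mu$ small enough for (v) to hold.
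\end{proof}

From now on $f,k_1,k_2,M$ are fixed, and constants may depend on them but not on $\ep$. We also fix a large integer $T_0$. We require that $S_t$ maps $\sA'$ within $r_0/2$ of $\Gamma$, and $\sD$ within $r_0/2$ of $\sK$, for all $t\ge T_0$.

\section{Estimates for the linearized equation}\label{linear}
Let $q=\|w\|^2/|w|^2\ge1$. The energy identity for \eqref{lin} and the logarithmic convexity argument of \cite{BT} give
\begin{equation}\label{BT}
\Big|\frac{\ud}{\ud t}\log|w|+q\Big|\le C\rho,\qquad q'\le\frac{|B_uw|^2}{2|w|^2}\le C\rho^2q .
\end{equation}
In particular, $w$ never vanishes.

\subsection{Moment estimates}
\begin{lem}\label{elliptic}
There is a finite set $\mathfrak F\subset H$ of trigonometric polynomials with the following property. If $\|w\|^2\le q|w|^2$, then there are $\psi\in\mathfrak F$ and $a\in H$, with $|a|=1$ and frequencies at most $C\sqrt q$, such that
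\[
|(B_aw,\psi)|\ge c|w| .
\]
\end{lem}

\begin{proof}
Let $j\in\{\pm(\alpha,0),\pm(\alpha,1)\}$. By \eqref{tri} and \eqref{fourier}, the map $w\mapsto P((\mathsf D\mathbf e_j)w)$ sends the mode $l$ to the mode $l+j$ and multiplies its norm by
\[
\frac{|l\times j|\,\big|2l\cdot j+|j|^2\big|}{2|l||l+j|}.
\]
For each $l$, one of these four numbers is nonzero. The largest stays bounded below as $|l|\to\infty$, because $(\alpha,0)$ and $(\alpha,1)$ are neither parallel nor orthogonal.

Let $\mathfrak F$ consist of the real and imaginary parts of these $\mathbf e_j$. Then $\max_{\psi\in\mathfrak F}|P((\mathsf D\psi)w)|\ge c|w|$ for all $w\in H$. Apply this to the part $\tilde w$ of $w$ with frequencies at most $C\sqrt q$, which satisfies $|w-\tilde w|\le|w|/C$. For $C$ large, we may take $a$ proportional to $P((\mathsf D\psi)\tilde w)$.
\end{proof}

\begin{prop}\label{qmom}
For every $r\ge1$ and all small $\ep$,
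\[
\limsup_{n\to\infty}\frac1n\sum_{k<n}\bE\sup_{[k,k+1]}q^r\le C_r\log^r(1/\sigma).
\]
\end{prop}

\begin{proof}
\underline{Step 1}: Start at time $0$ from deterministic data with $|w(0)|=1$. Write $\rho_0,q_0$ for the initial values of $\rho,q$, and put $\ell=c_1\rho_0^{-2}$, with $c_1$ small. If there is no jump and $\|z_0\|_3\le1$ on $[0,\ell]$, the local theory in $X$ gives $\rho\le C_1\rho_0$ on $[0,\ell]$. We claim that, with probability at least $1/40$,
\begin{equation}\label{drop}
\sup_{[0,\ell]}\rho\le C_1\rho_0\qquad\text{and}\qquad q(\ell)\le C\rho_0^2\log(q_0\rho_0/\sigma).
\end{equation}

Take $a$ and $\psi$ from Lemma \ref{elliptic}, applied to $w(0)$. Put $\tau=\min(\ell,c_1/q_0)$. Let $s\ge0$ be a rescaled bump function of integral one, supported in $(0,\tau)$. The force
\[
h=(\partial_t+A)(\zeta sa),\qquad\zeta=c\,\sigma q_0^{-5/2}\tau^{3/2},
\]
is admissible in \eqref{CM}. Fix a path without jumps such that $\|z_0\|_3\le\frac12$ on $[0,\ell]$. Let $(u,w)$ and $(\tilde u,\tilde w)$ be the solutions without and with $h$.

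Write $\tilde u-u=\zeta sa+e$. Duhamel's formula gives
\[
|e(t)|\le C\rho_0\int_0^t(t-t')^{-1/2}\big(\zeta s+|e|\big)\,\ud t',
\]
and hence $\int_0^\ell|e|\,\ud t\le C\sqrt{c_1}\,\zeta$.

Let $\phi$ solve the adjoint of \eqref{lin} along $u$, with $\phi(\ell)=\psi$. Duhamel's formula also gives $\|\phi-\psi\|_3\le C\sqrt{c_1}$ on $[0,\ell]$ and $|\tilde w-w(0)|\le C\sqrt{c_1}$ on $[0,\tau]$. Moreover $|\tilde w|\le2$ on $[0,\ell]$. By duality and \eqref{tri},
\[
(\tilde w(\ell)-w(\ell),\psi)=-\int_0^\ell(B_{\tilde u-u}\tilde w,\phi)\,\ud t=-\zeta\big[(B_aw(0),\psi)+O(\sqrt{c_1})\big].
\]
So at least one of $|w(\ell)|$ and $|\tilde w(\ell)|$ exceeds $c\zeta$.

The Wiener paths considered have probability at least $\frac12$. By \eqref{CM}, conditionally on the absence of jumps, the event
\[
\Big\{\sup_{[0,\ell]}\rho\le C_1\rho_0,\ |w(\ell)|\ge c\zeta\Big\}
\]
has probability at least $1/20$. On this event, the first inequality in \eqref{BT} gives $\int_0^\ell q\,\ud t\le C\log(1/\zeta)$. The second gives $q(\ell)\le2\min_{[0,\ell]}q$. This proves \eqref{drop}.

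\noindent\underline{Step 2}: Define stopping times $t_j$, with $t_0=0$, and write $\rho_j,q_j$ for the values at $t_j$. Let $t_{j+1}$ be the smaller of $t_j+c_1\rho_j^{-2}$ and the first time at which $\rho>C_1\rho_j$.

During one step, $q$ grows at most by the factor $e^{Cc_1}$. Choose $c_1=c_1(r)$ so that $e^{Cc_1r}\cdot\frac{39}{40}<1$. Step 1 then gives, for some $\varsigma<1$,
\[
\bE\big[q_{j+1}^r\mid\mathcal F_{t_j}\big]\le\varsigma q_j^r+C\rho_j^{4r}\log^r(1/\sigma).
\]
Summing over $j$, we obtain
\[
\bE\sum_{t_j\le n}q_j^r\le Cq_0^r+C\log^r(1/\sigma)\,\bE\sum_{t_j\le n}\rho_j^{4r}.
\]

Each step has its full length $c_1\rho_j^{-2}$ with conditional probability at least $1/40$. Hence $t_j\to\infty$, and
\[
\bE\sum_{t_j\in[k,k+1)}\rho_j^{4r}\le C\,\bE\sup_{[k,k+1]}\rho^{4r+2}.
\]
Each step meets at most two unit intervals, and $q\le2q_j$ during the step. The proposition now follows from \eqref{mom}.
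\end{proof}

\subsection{Alignment with the periodic orbit}
For $u$ in the basin of $\Gamma$, define
\[
p=D\Theta(u)w,\qquad w^s=w-p\,\gamma'(\Theta(u)).
\]
The number $p$ is conserved by the deterministic flow. Consider a quiet interval without jumps on which $u$ starts in $\sA'$, at time $0$ say. If $T_0$ is large enough, the hyperbolicity of $\Gamma$ gives
\begin{equation}\label{cone}
\begin{gathered}
\dist(u(t),\Gamma)\le C(e^{-ct}+\sigma^{1/2}),\\
|p(t')-p(t)|\le C\sigma^{1/2}|w(t)|\qquad(t\le t'\le t+T_0),\\
|w^s(t+T_0)|\le\tfrac14|w^s(t)|+C\big(\dist(u(t),\Gamma)+\sigma^{1/2}\big)|w(t)|.
\end{gathered}
\end{equation}
In particular, $|w(t')|\le C|w(t)|$ whenever $0\le t'-t\le\sigma^{-1/2}$.

We say that $(u,w)$ is \emph{aligned} if
\[
\dist(u,\Gamma)\le\sigma^{1/4}\qquad\text{and}\qquad|w^s|\le\sigma^{1/4}|p| .
\]
We shall show that the Wiener term aligns every $w$. This requires a more precise form of Lemma \ref{elliptic}.

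\begin{lem}\label{words}
There are an integer $m_0$ and a finite set $\mathfrak P\subset H$ of trigonometric polynomials with the following property. Let $\phi=D\Theta(\gamma(\theta))$ and $\|w\|^2\le q|w|^2$. Then there are $m\le m_0$, a unit vector $a_1\in H$ with frequencies at most $C\sqrt q$, and $a_2,\dots,a_m\in\mathfrak P$, such that
\[
|(B_{a_1}w,B_{a_2}^*\cdots B_{a_m}^*\phi)|\ge c|w| .
\]
\end{lem}

\begin{proof}
Let $\mathcal V$ be the smallest closed complex subspace of $C^\infty$ that contains $\phi$ and is invariant under all the operators $B^*_{\mathbf e_k}$. We show that $\mathcal V$ contains every Fourier mode.

By \eqref{fourier}, $n^{-3}B^*_{\mathbf e_{-nk}}B^*_{\mathbf e_{nk}}$ is a Fourier multiplier. Its symbol is bounded by a polynomial in $j$, uniformly in $n$, and it converges as $n\to\infty$ to
\[
2(k\times j)^2(k\cdot j)/|j|^2 .
\]
As $k$ varies, the numerators span all the cubic forms in $j$. In particular they span $j_1|j|^2$ and $j_2|j|^2$. So $\mathcal V$ is invariant under $\partial_x$ and $\partial_y$.

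The force is a trigonometric polynomial, so the Gevrey estimates of \cite{FT} show that $\gamma$ is analytic in space. They show the same for the periodic solution $D\Theta(\gamma)$ of the adjoint equation. A distribution that annihilates all the derivatives of $\phi$ therefore annihilates all its translates. Hence $\mathcal V$ contains each Fourier mode present in $\phi$, and $\phi\ne0$.

By \eqref{fourier}, we can pass from a mode $j$ to a mode $j'$ whenever $j\times j'\ne0$ and $2j\cdot j'\ne|j|^2$. Any two modes are connected in two such steps.

Thus each $\psi\in\mathfrak F$ can be approximated in $W^{1,\infty}$ by a finite combination of real fields $B_{a_2}^*\cdots B_{a_m}^*\phi$. We conclude by Lemma \ref{elliptic}, \eqref{tri} and compactness in $\theta$.
\end{proof}

\begin{prop}\label{align}
Let $T=\lfloor\ep^{-1/10}\rfloor$. There is $p_0>0$ such that, for small $\ep$ and each integer $t_0$, the following holds outside an event of probability at most $\exp(-\ep^{-1/20})$.

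Suppose that $\dist(u(t_0),\Gamma)\le r_0$, that $q\le\sigma^{-p_0}$ on $[t_0,t_0+T]$, and that $[t_0,t_1]$ is quiet and contains no jump. Then $(u,w)$ is aligned on $[t_0+T,t_1]$.
\end{prop}

\begin{proof}
The jumps are independent of $W$, so we may condition on their absence. By \eqref{cone}, after a time $C\log(1/\sigma)$ we have $\dist(u,\Gamma)\le C\sigma^{1/2}$.

From then on, the cone $\{|w^s|\le|p|\}$ is invariant under steps of length $T_0$. A pair in the cone becomes aligned after a further time $C\log(1/\sigma)$, and remains so. Outside the cone, $|w^s|$ is at least halved at each step.

Let $T_1=C_2\log(1/\sigma)$, rounded up to a multiple of $T_0$, with $C_2$ large. Start at time $0$ with
\[
|w(0)|=1,\qquad q(0)\le q_*:=\sigma^{-p_0},\qquad\|u(0)-\gamma(\theta)\|_3\le C\sigma^{1/2}.
\]
We claim that, with probability at least $c>0$,
\begin{equation}\label{capture}
[0,T_1]\text{ is quiet}\qquad\text{and}\qquad|p(T_1)|\ge\sigma^{2m_0}.
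\end{equation}
For $C_2$ large, this forces $w$ into the cone. The proposition then follows by making $cT/T_1$ consecutive attempts and using the Markov property.

\noindent\underline{Step 1}: A derivative along $\Gamma$.

Let $\bar u(t)=S_t\gamma(\theta)$, and take $a_1,\dots,a_m$ from Lemma \ref{words}. Put $\tau=c_1/q_*$. Let $s_1,\dots,s_m\ge0$ be rescaled bump functions of integral one, supported in consecutive subintervals of $(0,\tau)$. For $\zeta\in\R^m$, the field
\[
\bar u+\sum_j\zeta_js_j(t)a_j
\]
solves the deterministic equation with an additional force $h(\zeta)$. This force is a quadratic polynomial in $\zeta$, with $h(0)=0$. Since $\bar u$ is smooth, its coefficients have norm at most $q_*^C$ in $L^2(0,\tau;D(A^{5/2}))$.

Let $\Psi(u(0),(z_n),\zeta)$ be the value of $p(T_1)$ when $h(\zeta)$ is added to the forcing. If $u(0)=\gamma(\theta)$ and the $z_n$ vanish, then $u=\bar u$ after time $\tau$. In that case $\Psi=D\Theta(\bar u(\tau))w(\tau)$.

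We differentiate Duhamel's formula for $w$ once in each $\zeta_j$, at $\zeta=0$. Between the factors $B_{a_j}$ there appear propagators of \eqref{lin} over times less than $\tau$. The first one changes $w(0)$ by $O(\sqrt{\tau q_*})$ in $H$. The others act by duality on fixed smooth fields. Hence \eqref{tri} gives
\[
\partial_{\zeta_1}\cdots\partial_{\zeta_m}\Psi=(-1)^m\big(B_{a_1}w(0),B_{a_2}^*\cdots B_{a_m}^*\phi\big)+O(\sqrt{c_1}).
\]
For $c_1$ small, this has modulus at least $c$.

\noindent\underline{Step 2}: Perturbation.

The time-one solution map is smooth in the initial datum, in $z_n$ and in the force, with derivatives bounded on bounded sets. By \eqref{cone}, products of its linearizations along quiet orbits near $\Gamma$ are bounded up to time $T_1$. We differentiate the orbit repeatedly and use the discrete Duhamel formula. This shows that the derivatives of $\Psi$ of order at most $m+1$ are bounded by $(q_*T_1)^C$, for quiet paths and for $\zeta$ in the cube
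\[
[0,\zeta_0]^m,\qquad\zeta_0=\sigma q_*^{-C}.
\]

Choose $p_0$ so small that $\sigma^{1/2}(q_*T_1)^C\to0$. Then the mixed derivative of Step 1 keeps its sign, and has modulus at least $c/2$, for all quiet paths and all $\zeta$ in the cube. Integrating over the cube, we find a vertex at which
\[
|\Psi|\ge c\zeta_0^m\ge\sigma^{2m_0}.
\]

The $2^m$ forces $h(\zeta)$ at the vertices are admissible in \eqref{CM}, and they change $z_0$ by $O(\sigma)$. With probability at least $\frac12$, the Wiener path is quiet with half the allowed bound, so all of its $2^m$ shifts are quiet. Now \eqref{capture} follows from \eqref{CM}.
\end{proof}

\section{Passage to the limit $\ep\to0$}\label{limit}
We call a time $t$ \emph{calm} if there is no jump in $(t-T_0,t]$.

\begin{lem}\label{near}
For small $\ep$ and all sufficiently large $t$,
\[
\bP\big(t\text{ is calm and }\dist(u(t),\Gamma)>r_0\big)\le C\ep^{7/4}.
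\]
\end{lem}

\begin{proof}
Let $t_*$ be the time of the last reset before $t$, and put $T_c=T_*+7T_0$. We discard four exceptional events.

(a) $t-t_*\notin[\ep^{-5/4},\ep^{-4}]$. This has probability at most $C\ep^{7/4}$.

(b) $[t-\ep^{-4},t]$ is not quiet, or it contains six kicks in some interval of length $T_c$. This has probability at most $C\ep^{-4}\ep^6$.

(c) $\|u(t_*-)\|>R_0$. For a large deterministic time $t'$, apply \eqref{absorb} on $[t'-\ep^{-1/2},t']$ and use \eqref{mom}. This gives $\bP(\|u(t')\|>R_0)\le C\ep^2$. The resets after $t'$ are independent of the past, so integrating over the position of $t_*$ gives the same bound for (c), outside (a).

(d) Divide $[t-\frac12\ep^{-5/4},t]$ into blocks of length $3T_0$. Call a block successful if its only jump is a kick in its middle third, and if this kick sends the state into $\sA$ in case the state was within $r_0$ of $\sK$. By Proposition \ref{skeleton}(iv), each block is successful with conditional probability at least $c\ep$. We discard the event that none is, which has probability at most $\exp(-c\ep^{-1/4})$.

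Outside these events, we compare $u$ with the solution without Wiener term, on intervals of length at most $T_c$. Each such interval contains at most five kicks, and calm times are never more than $6T_0$ apart.

By Proposition \ref{skeleton}(iii) and the choice of $T_0$, $u$ is within $r_0$ of $\sK$ at a calm time before $t_*+T_c$. By (ii) and induction, the same holds at all the calm times after $t_*+2T_c$. At the end of a successful block, $u$ is therefore within $r_0$ of $\Gamma$. By (ii) and induction again, it is so at all the later calm times up to $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For a kick that occurs at an aligned pair $(u,w)$, set
\[
\chi=\frac{D\Theta(u+k_\vartheta)w}{D\Theta(u)w}.
\]
As a function of $\vartheta$, this is within $C\sigma^{1/4}$ of $\chi_{\Theta(u)}$ in $C^1$. By Proposition \ref{skeleton}(v), for small $\ep$,
\begin{equation}\label{gain}
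\frac1{2\pi}\int\log|\chi|\,\ud\vartheta\ge2,\qquad\big|\{\vartheta:|\chi|<\ep^{1/4}\}\big|\le C\ep^{1/4}.
\end{equation}

\noindent\underline{Step 1}: The good events.

Let $I_n=[n-3T,n+1]$, with $T=\lfloor\ep^{-1/10}\rfloor$. Let $\mathcal G_n$ be the event that all of the following hold:
\begin{enumerate}
\item[(a)] $I_n$ is quiet and contains no reset and at most one kick;
\item[(b)] $q\le\sigma^{-p_0}$ on $I_n$, and $\dist(u(t),\Gamma)\le r_0$ at each calm integer $t\in I_n$;
\item[(c)] no exceptional event of Proposition \ref{align} with $t_0\in I_n$ occurs;
\item[(d)] no kick in $I_n$ occurs at an aligned pair with $|\chi|<\ep^{1/4}$.
\end{enumerate}

Condition (a) fails with probability $O(\ep^2T^2)$. By Lemma \ref{near}, and Proposition \ref{qmom} with $r$ large, condition (b) fails with probability $O(T\ep^{7/4})$ on average over $n$. The probability that (c) fails is smaller than any power of $\ep$. By \eqref{gain}, condition (d) fails with probability $O(T\ep^{5/4})$. Altogether,
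\begin{equation}\label{bad}
\limsup_{n\to\infty}\frac1n\sum_{k<n}\bP(\mathcal G_k^c)\le C\ep^{23/20}.
\end{equation}

\noindent\underline{Step 2}: The increments on $\mathcal G_n$.

Define
\[
\Phi_n=\begin{cases}\log|p(n)|&\text{if }u(n)\in\sA'\text{ and }|p(n)|\ge\ep^{1/2}|w(n)|,\\\log|w(n)|&\text{otherwise.}\end{cases}
\]
Then $\big|\Phi_n-\log|w(n)|\big|\le C\log(1/\ep)$. Let $Y_n$ be the sum of $\log\max(|\chi|,\ep^{1/4})$ over the kicks in $(n,n+1]$ that occur at aligned pairs.

Suppose that $\mathcal G_n$ holds. If there is no kick in $I_n$ after time $n-T-T_0$, then Proposition \ref{align} with $t_0=n-T$ shows that the pair is aligned on $[n,n+1]$.

Otherwise, Proposition \ref{align} with $t_0=n-3T+T_0$ shows that the pair is aligned on an interval ending at the kick. The kick multiplies $p$ by $\chi$, and $|\chi|\ge\ep^{1/4}$. By \eqref{cone}, from then until time $n+1$ we have $u\in\sA'$ and $|p|\ge c\ep^{1/4}|w|$.

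In both cases, $\Phi=\log|p|$ at times $n$ and $n+1$. Since $\sigma^{1/2}=\ep^2$, \eqref{cone} gives
\[
\Phi_{n+1}-\Phi_n\ge Y_n-C\ep^{7/4}\qquad\text{on }\mathcal G_n .
\]
The pair is aligned on $[n,n+1]$ whenever $\mathcal G_n$ holds and $I_n$ contains no kick. So the compensation formula for $\pi$ and \eqref{gain} give
\[
\bE Y_n\ge2\ep\big(1-\bP(\mathcal G_n^c)-C\ep T\big).
\]

\noindent\underline{Step 3}: The increments on $\mathcal G_n^c$.

Let $\nu_n$ be the number of kicks in $(n,n+1]$. By \eqref{BT}, we always have
\[
\Phi_{n+1}-\Phi_n-Y_n\ge-\Xi_n,\qquad\Xi_n=C(1+\nu_n)\log(1/\ep)+C\sup_{[n,n+1]}(q+\rho).
\]
By Proposition \ref{qmom} and \eqref{mom}, the averages of $\bE\,\Xi_n^r$ over $n$ are asymptotically at most $C_r\log^r(1/\ep)$. H\"older's inequality with $r$ large and \eqref{bad} then yield
\[
\limsup_{n\to\infty}\frac1n\sum_{k<n}\bE\big[\mathbf 1_{\mathcal G_k^c}\Xi_k\big]\le C\ep^{11/10}.
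\]

Summing the increments, we obtain
\[
\liminf_{n\to\infty}\frac1n\bE\log|w(n)|\ge2\ep-C\ep^{11/10}.
\]
The constant does not depend on the initial data. This proves \eqref{growth} for small $\ep$. The assertion on $\Lambda$ follows by taking $u(0)$ stationary, since $\|J_n\|\ge|w(n)|/|w_0|$.
\end{proof}

\appendix
\section{About the stability of the Kolmogorov flow}
We complete the proof of Lemma \ref{spec}. Perturbations independent of $x$ obey the heat equation. The others split, after rescaling, into classes with vorticity
\[
\sum_na_ne^{i\kappa x+i(\eta+n)y},\qquad\kappa\in\kappa_1\Z\setminus\{0\},\quad\eta\in N^{-1}\Z,\qquad\kappa_1=\alpha/N .
\]
By symmetry we may assume $\kappa>0$ and $0\le\eta\le\frac12$. Put
\[
d_n=\kappa^2+(\eta+n)^2,\qquad g_n=1-1/d_n,\qquad b_n=g_na_n,\qquad\varrho=R\kappa/2 .
\]
The eigenvalue problem is the recurrence of \cite{MS}:
\begin{equation}\label{rec}
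(\lambda+d_n)a_n=\varrho\,(b_{n+1}-b_{n-1}).
\end{equation}

\begin{lem}\label{bloch}
For $N$ large and $R=R_c$, every class other than $(\kappa,\eta)=(\kappa_1,0)$ has its spectrum in $\{\Re\lambda<0\}$.
\end{lem}

\begin{proof}
This is clear for $R=0$. By continuity in $R$, it suffices to exclude eigenvalues $\lambda=is$, $s\in\R$, for $R\le R_c$. We may assume $R^2\le2.1$. We write $\mathsf h(d)=(d-1)/d^2$, and note that $\mathsf h\le\frac14$.

\noindent\underline{Step 1}: Reduction to one equation.

If $d_0\ge1$, we multiply \eqref{rec} by $\bar b_n$ and sum over $n$. The real part gives $\sum d_ng_n|a_n|^2=0$, and hence $a=0$.

Let then $d_0<1$, so that $g_n>0$ for $n\ge1$ and for $n\le-2$. The same summation over $n\ge2$ and over $n\le-2$ gives
\[
4|b_{\pm2}|^2\le\mp\varrho\Re(b_{\pm1}\bar b_{\pm2}).
\]
Hence $\mp\varrho b_{\pm2}=P_\pm a_{\pm1}$, where $\Re P_\pm$ has the sign of $g_{\pm1}$ and
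\[
|P_\pm|\le R^2\kappa^2|g_{\pm1}|/16\le d_{\pm1}/2 .
\]
For the last inequality we used $d_{\pm1}\ge\frac14+\kappa^2$. The equations $n=0,\pm1$ now give $a_0\ne0$ and
\begin{equation}\label{disp}
\lambda+d_0=K\sum_\pm\frac{g_{\pm1}}{\lambda+d_{\pm1}+P_\pm},\qquad K=\frac{R^2\kappa^2(1-d_0)}{4d_0}\le\frac{R^2}4 .
\end{equation}
For the critical class and $\lambda=0$ we have $P_\pm=O(\kappa_1^4)$, so \eqref{disp} yields
\begin{equation}\label{Rc}
\tfrac12R_c^2=1+3\kappa_1^2+O(\kappa_1^4).
\end{equation}

\noindent\underline{Step 2}: First bounds.

In \eqref{disp}, a term with $g\ge0$ has real part at most $\frac14$, and a term with $g<0$ has negative real part. So $d_0\le R^2/8\le0.27$.

If $g_{-1}<0$, we get the better bound $d_0^2\le R^2\kappa^2/16\le0.132\kappa^2$. It implies $\kappa^2\le0.132$, $\eta\le0.183$ and $d_{-1}\ge\frac23$.

\noindent\underline{Step 3}: Conclusion.

Removing $P_\pm$ changes the right-hand side of \eqref{disp} by at most
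\[
\frac{R^4\kappa^2}{32}\sum_\pm\mathsf h(d_{\pm1})^2 .
\]
We have $d_{\pm1}=1+d_0\pm2\eta$. So the last sum is at most $2d_0^2+8\eta^2$ if $g_{-1}\ge0$, and at most $2d_0^2+29\eta^2$ if $g_{-1}<0$. By Step 2, the change is at most $0.3\kappa^2d_0^2+0.6\eta^2$ in both cases.

Put $e=1+d_0$ and $\Sigma=e^2+4\eta^2+s^2$. Since $\Sigma\ge2d_0e$,
\[
\Re\sum_\pm\frac{g_{\pm1}}{is+d_{\pm1}}=\frac{2d_0\Sigma-16e\eta^2}{\Sigma^2-16e^2\eta^2}\le\frac{2d_0}\Sigma\le\frac{2d_0}{(1+d_0)^2}.
\]
Moreover $(1-d_0)/(1+d_0)^2\le1-2d_0$ for $d_0\le0.27$. The real part of \eqref{disp} therefore gives
\[
0.4\,\eta^2\le\kappa^2\big(\tfrac12R_c^2-1-1.9\,d_0\big).
\]
By \eqref{Rc}, for $N$ large this forces $d_0\le1.7\kappa_1^2$, so that $\kappa=\kappa_1$. It then forces $\eta^2\le8\kappa_1^4<N^{-2}$, so that $\eta=0$.
\end{proof}

\end{document}
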